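\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand\rmrk[1]{\medskip\par\noindent\emph{#1. }}
\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\uhp{\mathfrak H}
\newcommand\E{\mathcal E}
\newcommand\Cv{\mathcal C}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\ld{\lambda}
\newcommand\bt{\beta}
\newcommand\e{\varepsilon}

\begin{document}
\title{Modular forms of complex weight and monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We continue automorphic forms for the modular group analytically in the weight. Apart from the eigenvalue belonging to the powers $\eta^{2r}$ of the Dedekind eta-function, all Laplace eigenvalues in real weight turn out to be branches of one analytic function, and every permutation of finitely many of them is produced by a loop of complex weights. This function meets the holomorphic forms near weight one. Its limit values at weight zero are $\frac14$, the eigenvalues of the Maass cusp forms, and the numbers attached to the zeros of the Riemann zeta-function.

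We deduce that for all but countably many weights the eigenvalues and Fourier coefficients of all Maass forms are algebraically independent. We prove the same for the periods of $\eta^{2r}$ and the corresponding derivatives of $L$-functions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section*{Introduction}

In even weight the arithmetic of modular forms rests on the Hecke operators and on the rational structure of Eichler cohomology. Together they give Manin's theorem \cite{Ma73} that the critical $L$-values of an eigenform are algebraic multiples of two periods. Knopp \cite{Kn74} carried the cohomological description over to real weights, and Bruggeman, Choie and Diamantis \cite{BCD} to complex weights. Two aims stand behind the latter work. One is to treat holomorphic forms and Maass forms together. The other is to find algebraic structure in the periods of forms that vary with the weight, and through these in derivatives of $L$-functions.

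In general weight neither the Hecke operators nor the rational structure is available, and it is not clear what should take the place of the Galois group. We show that for the modular group $\Gamma=\mathrm{SL}_2(\ZZ)$ the monodromy in the complex weight does. It joins all Maass forms to one another and connects them with the holomorphic forms. It is also large enough to decide which algebraic relations hold identically in the weight.

We consider functions of weight $r$ with the multiplier system of $\eta^{2r}$, and the operator
\[ L_r=-y^2(\partial_x^2+\partial_y^2)+iry\,\partial_x\,. \]
The multiplier system has period $12$ in $r$, and for $0<r<12$ the spectrum of $L_r$ is discrete. By Rellich's theorem the eigenvalues, counted with multiplicity, are the values of real-analytic functions $\ld_0,\ld_1,\ld_2,\ldots$ on $(0,12)$. Here $\ld_0(r)=\frac r2(1-\frac r2)$ belongs to $y^{r/2}\eta^{2r}$, and the others belong to non-holomorphic Maass forms. By $U$ we denote a complex neighbourhood of $(-12,12)$, fixed in \S\ref{s-spaces}.

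\begin{mainthm}\label{A}
Let $\sigma$ be a permutation of $\{1,\ldots,N\}$. There is a closed path in $U\smallsetminus\{0\}$, based at a point of $(0,12)$, along which $\ld_1,\ldots,\ld_N$ continue analytically and return as $\ld_{\sigma(1)},\ldots,\ld_{\sigma(N)}$.
\end{mainthm}

So the $\ld_k$ with $k\geq1$ are all branches of one multivalued function $\Lambda$ on $U\smallsetminus\{0\}$. The theorem may be compared with Maeda's conjecture \cite{HM97}, which predicts that the Galois group permutes the cuspidal eigenforms of level one and given weight in all possible ways.

\begin{mainthm}\label{B}
\begin{enumerate}
\item[i)] There are weights $r$ arbitrarily near $1$ at which a branch of $\Lambda$ takes the value $\ld_0(r)$ and the continued Maass form becomes $y^{r/2}\eta^{2r}$.
\item[ii)] The finite limits of branches of $\Lambda$, as $r$ tends to $0$ along a ray or a logarithmic spiral, are exactly the following numbers:
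\begin{enumerate}
\item[a)] $\frac14$;
\item[b)] the eigenvalues of the Maass cusp forms of weight $0$ for $\Gamma$;
\item[c)] the numbers $\frac\rho2(1-\frac\rho2)$, with $\rho$ a non-trivial zero of $\zeta(s)$.
\end{enumerate}
\end{enumerate}
\end{mainthm}

The numbers in b) and c) are the values $s(1-s)$ at the non-real zeros of the Selberg zeta-function of $\Gamma$. Hence all these zeros are determined by the germ of a single eigenvalue at a single weight.

Let $a_{k,n}(r)$, $n\in\ZZ$, be the Fourier coefficients of the Maass form with eigenvalue $\ld_k(r)$, taken with respect to the Whittaker functions in \eqref{W}. We will see that one can normalize by $a_{k,0}=1$, except at isolated weights.

\begin{mainthm}\label{C}
The functions $r$, $\ld_k(r)$ and $a_{k,n}(r)$, with $k\geq1$ and $n\neq0$, are algebraically independent over $\CC$. For all but countably many $r\in(0,12)$ their values are algebraically independent over $\QQ$.
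\end{mainthm}

On the holomorphic side we put, for $r>0$ and $x\in\QQ$,
\[ I(r,s;x)=\int_0^\infty\eta^{2r}(x+iy)\,y^{s-1}\,dy\,. \]
This is the completed $L$-function of $\eta^{2r}$ with an additive twist. Its values at $s=r-1-j$ with $j\in\ZZ_{\geq0}$ are the periods. Up to elementary factors they are the asymptotic coefficients at $t=x$ of the Eichler integral $\int_x^{i\infty}\eta^{2r}(z)(z-t)^{r-2}dz$; compare \cite[\S2.4, \S14.1]{BCD}.

\begin{mainthm}\label{D}
The functions $r\mapsto(\partial_s^lI)(r,r-1-j;x)$, with $j,l\in\ZZ_{\geq0}$ and $x\in\QQ\cap[0,1)$, are algebraically independent over the field of meromorphic functions on $\CC$. For all but countably many $r>0$ their values are algebraically independent over $\QQ(r)$.
\end{mainthm}

\rmrk{What is not proved} We treat only the modular group. Theorems \ref{C} and~\ref{D} say nothing about a weight given in advance. In particular we do not prove that the cuspidal spectrum in weight $0$ is simple, and we obtain no algebraicity result for derivatives of $L$-functions in integral weight. For the family $\eta^{2r}$, Theorem~\ref{D} shows that such a result cannot come from an algebraic relation among these periods that persists under variation of the weight.

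\rmrk{Comparison with earlier work} The variation of the spectrum with the weight was investigated by Bruggeman \cite{Br85,Br94}. He continued the Eisenstein series in two variables, and found eigenvalues that tend to $\frac14$ as $r\downarrow0$. Str\"omberg \cite{St08} computed the eigenvalue curves and observed their avoided crossings. We use Bruggeman's framework. As far as we know, the monodromy has not been considered. That the eigenvalues of an operator may be branches of one function was discovered by Bender and Wu \cite{BW69} for the quartic oscillator, and proved in that case by Eremenko and Gabrielov \cite{EG09}.

\rmrk{Overview of the paper} In Sections \ref{s-def} and~\ref{s-quarter} we define an analytic curve that contains the eigenvalues, and describe it near the eigenvalue $\frac14$. Section~\ref{s-mon} has the main idea. Winding many times around $r=0$ pushes any finite number of the eigenvalues close to $\frac14$, where they stay if $r$ then moves a bounded distance. At $r=-1$ the form $\bar\eta^{\,2}$ has eigenvalue $\frac14$. There the equation of the curve degenerates to $t\cot t=c$, whose monodromy can be computed. Section~\ref{s-all} shows that no eigenvalues have been missed. Theorem~\ref{B} is proved in Section~\ref{s-lim}, and Theorems \ref{C} and~\ref{D} in Section~\ref{s-ind}.

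\section{Definitions and notations}\label{s-def}

\subsection{Eigenfunctions of weight $r$}
We write $z=x+iy$ for points of the upper half-plane $\uhp$, and put $\vartheta=2\im\log\eta$, with $\log\eta(z)=\frac{\pi iz}{12}-\sum_{n\geq1}\sigma_{-1}(n)e^{2\pi inz}$. A function $\phi$ has \emph{weight} $r\in\CC$ if $e^{-ir\vartheta}\phi$ is $\Gamma$-invariant. We use throughout
\[ \ld=\tfrac14(1-w^2)\,,\qquad \bt_n=4\pi\bigl(n+\tfrac r{12}\bigr)\,,\qquad [f,g]=fg'-f'g\,, \]
and $\e_n=1$ for $n\geq0$, $\e_n=-1$ for $n<0$.

If $\phi$ has weight $r$ and $L_r\phi=\ld\phi$, then $\phi=\sum_nf_n(y)e^{i\bt_nx/2}$, where the \emph{term of order $n$} satisfies
\[ y^2f_n''=\bigl(\tfrac14\bt_n^2y^2-\tfrac r2\bt_ny-\ld\bigr)f_n\,. \]
The solutions
\[ \mu_{n,w}(y)=y^{(1+w)/2}e^{-\bt_ny/2}\,{}_1F_1\bigl(\tfrac{1+w-r}2;1+w;\bt_ny\bigr) \]
are entire in $r$ and holomorphic in $w\notin\ZZ_{<0}$, and $[\mu_{n,-w},\mu_{n,w}]=w$. If $\re\e_n\bt_n>0$, the decaying solution is the Whittaker function $W_n(y)=W_{\e_nr/2,w/2}(\e_n\bt_ny)$. It is entire in $\ld$, and for $w\notin\ZZ$ we have by \cite[13.14.33]{DLMF}
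\begin{equation}\label{W}
W_n=\sum_\pm c_n(\pm w)\,(\e_n\bt_n)^{(1\pm w)/2}\,\mu_{n,\pm w}\,,\qquad c_n(w)=\frac{\Gamma(-w)}{\Gamma\bigl(\frac{1-w-\e_nr}2\bigr)}\,.
\end{equation}

The reflection $\phi\mapsto\phi(-\bar z)$ sends eigenfunctions of weight $r$ to eigenfunctions of weight $-r$, and terms of order $n$ to terms of order $-n$. For real $r$ and $\ld$, complex conjugation does the same.

For real $r$, let $\mathrm E$ be the composition of the Maass lowering operators $iy\partial_x-y\partial_y+\frac p2$ for $p=r,r-2,\ldots,r-10$. Since $\eta^{24}$ has trivial multiplier system, $\mathrm E$ maps eigenfunctions of weight $r$ to eigenfunctions of weight $r-12$. It sends terms of order $n$ to terms of order $n+1$, and preserves exponential decay. The kernel of a lowering operator has eigenvalue $\frac p2(1-\frac p2)\leq\frac14$. So for $\ld>\frac14$ the operator $\mathrm E$ is injective on each term.

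\subsection{Spaces with free Fourier terms}\label{s-spaces}
Choose a smooth real function $\theta$ such that $\theta-\vartheta$ is $\Gamma$-invariant and $\theta=\pi x/6$ for $y\geq2$. The $1$-form $\omega=d\theta-\frac{dx}{2y}$ is invariant. Under $\phi=e^{ir\theta}h$ the operator $L_r$ corresponds to the form
\[ q_r(h,k)=\int_{\Gamma\backslash\uhp}\Bigl(\langle dh+ir\omega h,\,dk+i\bar r\omega k\rangle-\tfrac{r^2}4\,h\bar k\Bigr)\frac{dx\,dy}{y^2} \]
on invariant functions. For $y\geq2$ we have $h=\sum f_n(y)e^{2\pi inx}$. For real $r$ the term of order $n$ contributes to $q_r(h,h)$ in that region the amount
\begin{equation}\label{term}
\int_2^\infty\Bigl(y^2|f_n'|^2+\bigl(\tfrac14\bt_n^2y^2-\tfrac r2\bt_ny\bigr)|f_n|^2\Bigr)\frac{dy}{y^2}\,.
\end{equation}

Let $M\geq0$. We denote by $h^{[M]}$ the result of deleting from $h$ the terms with $|n|\leq M$ in the region $y>2$. Let $V_M$ consist of those $h^{[M]}$, with $h$ locally in the Sobolev space $H^1$, that are square integrable together with their gradients on both sides of $y=2$. This Hilbert space embeds compactly in $L^2(\Gamma\backslash\uhp)$; see \cite{CdV}. The functionals $\delta_nh=f_n(2)$, $|n|\leq M$, are bounded on it.

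On $V_M$ the form $q_r$, integrated separately over both sides, is bounded and polynomial in $r$. By \eqref{term} it is coercive, up to a multiple of the $L^2$-norm, for real $r$ with $|r|<12(M+1)$. This remains true on a connected complex neighbourhood $U_M$ of that interval. We put $U=U_0$, chosen inside the strip $|\re r|<12$.

For $r\in U_M$, let $\E_M(r,\ld)$ be the space of eigenfunctions $\phi=e^{ir\theta}h$ of weight $r$ with $h^{[M]}\in V_M$. So no condition is put on the terms with $|n|\leq M$. By Green's formula, $\phi\mapsto\bigl(h^{[M]},(f_n'(2))_n\bigr)$ identifies $\E_M(r,\ld)$ with the space of $(h,b)\in V_M\times\CC^{2M+1}$ that satisfy
\begin{equation}\label{weak}
q_r(h,k)-\ld\,(h,k)=\sum_{|n|\leq M}b_n\,\overline{\delta_nk}\qquad\text{for all }k\in V_M\,.
\end{equation}
Hence $\E_M$ is the kernel of a holomorphic family of Fredholm operators of index $2M+1$ on $U_M\times\CC$. If $\phi,\psi\in\E_M(r,\ld)$ have terms $f_n,g_n$, then Green's formula for $\phi$ and $\psi(-\bar z)$ gives
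\begin{equation}\label{lagr}
\sum_{|n|\leq M}[f_n,g_n]=0\,,
\end{equation}
since the Wronskians of the decaying terms vanish.

We use the theorem of Rellich and Kato \cite[Ch.~VII, Thm.~3.9, Rem.~4.22]{Kato}. It says that a family of closed symmetric forms with fixed domain and compact resolvent, analytic on a real interval, has a complete orthonormal system of eigenvectors that are analytic on the whole interval, with analytic eigenvalues. This applies to $q_r$ on $\{h:dh,\,yh\in L^2\}$ for $0<r<12$, which gives the eigenvalues of $L_r$. It also applies to $q_r$ on $V_0$ for $-12<r<12$. In the second case we write $\psi_j(r)$ for the eigenvectors and $\nu_j(r)$ for the eigenvalues.

\subsection{The eigencurve}
Near any point of $U\times\CC$ the Fredholm family for $M=0$ reduces to a holomorphic matrix with $d$ rows and $d+1$ columns. Its signed maximal minors give a holomorphic section $e(r,\ld)\in\E_0(r,\ld)$, which is non-zero exactly where $\dim\E_0=1$. Let $e_0$ be its term of order $0$.

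We call $(r,\ld)$ \emph{regular} if $\E_0(r,\ld)$ has no non-zero element with $f_0=0$. By \eqref{lagr} the terms of order $0$ of the elements of $\E_0$ are all proportional. So at regular points $\E_0=\CC\,e$ and $e_0\neq0$, and at the other points $e_0=0$. For real $r$ and $\ld$ the function $e_0$ is a multiple of a real function, since $\E_0$ is stable under $\phi\mapsto\overline{\phi(-\bar z)}$.

We put $\bt_0=\pi r/3=e^u$, and view $W_0$ as an entire function of $(u,\ld)$. The \emph{eigencurve} $\Cv$ is the set of $(u,\ld)$, with $r\in U$, for which $\E_0(r,\ld)$ has a non-zero element with $f_0\in\CC\,W_0$. Its points with $u$ real are the eigenvalues of $L_r$. Locally $\Cv$ is given by $[e_0,W_0]=0$, so it is an analytic curve. With
\[ J(r,w)=[e_0,\mu_{0,w}]\,,\qquad H(r,w)=\frac{\Gamma(1-w)}{\Gamma\bigl(\frac{1-w-r}2\bigr)}\,J(r,w)\,, \]
formula \eqref{W} turns this equation into
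\begin{equation}\label{curve}
w^{-1}\Bigl(e^{wu/2}H(r,w)-e^{-wu/2}H(r,-w)\Bigr)=0\,.
\end{equation}
The function $H$ is single-valued around $r=0$. Only $u$ records how often a path has wound around that point.

\subsection{Related work}
Truncated forms of this kind go back to Lax and Phillips and to Colin de Verdi\`ere \cite{CdV}. Their use in varying weight is due to Bruggeman \cite{Br85,Br94}. The section $e$ is a normalization of his Eisenstein series in two variables.

\section{The eigencurve near the eigenvalue $\frac14$}\label{s-quarter}

\subsection{Regular points}
The following estimate is obtained by a classical argument.

\begin{lem}\label{reg}
All real points $(r,\ld)$ with $|r|\leq1$ and $\ld\leq9$ are regular.
\end{lem}

\begin{proof}
Let $\phi\in\E_0(r,\ld)$ be non-zero with $f_0=0$. Then $(\ld+\frac{r^2}4)\|\phi\|^2$ is the integral of the invariant function $|y\partial_y\phi|^2+|(y\partial_x-\frac{ir}2)\phi|^2$ over the standard fundamental domain. The region $|x|\leq\frac12$, $y\geq\frac{\sqrt3}2$ contains that domain and is covered by two copies of it. In this region $|\frac12\bt_ny-\frac r2|\geq2\pi\cdot\frac{11}{12}\cdot\frac{\sqrt3}2-\frac12>\sqrt{20}$ for $n\neq0$. Parseval's formula gives $2(\ld+\frac14)\geq20$.
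\end{proof}

So on a complex neighbourhood of $[-1,1]\times\{\frac14\}$ we can fix one holomorphic generator $e$, for instance by $e_0(2)+ie_0'(2)=1$.

Let $\Sigma$ be the set of eigenvalues of the Maass cusp forms of weight $0$. The point $(0,\ld)$ is regular precisely if $\ld\notin\Sigma$. Put $\zeta^*(s)=\pi^{-s/2}\Gamma(\frac s2)\zeta(s)$. The completed Eisenstein series is holomorphic for $w\neq\pm1$ and has the terms
\begin{align*}
f_0&=\zeta^*(1+w)\,y^{(1+w)/2}+\zeta^*(w)\,y^{(1-w)/2}\,,\\
f_n&=2|n|^{w/2}\sigma_{-w}(|n|)\sqrt y\,K_{w/2}(2\pi|n|y)\qquad(n\neq0)\,;
\end{align*}
see \cite[\S3.4]{Iw}. It spans $\E_0(0,\ld)$ for $\ld\notin\Sigma\cup\{0\}$. Hence no term of $e(0,\frac14)$ vanishes. Moreover, for $w\notin\ZZ\smallsetminus\{0\}$ and $\ld\notin\Sigma$ we have, up to a non-vanishing factor depending on $\ld$,
\begin{equation}\label{H0}
H(0,w)=\pi^{(w-1)/2}\,w\,\Gamma(1-w)\,\zeta(1-w)\,.
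\end{equation}
In particular $H(0,0)\neq0$.

\subsection{The weights $1$ and $-1$}

\begin{lem}\label{pm1}
Up to holomorphic factors without zeros, $H(r,w)$ equals $1+r+w$ near $(-1,0)$, and $(1-r)^2-w^2$ near $(1,0)$.
\end{lem}

\begin{proof}
The functions $y^{r/2}\eta^{2r}$ and $y^{-r/2}\exp(-2r\,\overline{\log\eta})$ lie in spaces $\E_0(r,\ld)$. Their terms of order $0$ are $\mu_{0,r-1}$ and $\mu_{0,-r-1}$, respectively. So near $(\pm1,0)$ the function $J$ vanishes on the line $w=\pm r-1$. At $(\pm1,0)$ the term $e_0$ is a non-zero multiple of $\mu_{0,0}$. As $e$ depends only on $w^2$, we find there $\partial_wJ=[e_0,\partial_w\mu_{0,w}]$. This is non-zero, by differentiation of $[\mu_{0,-w},\mu_{0,w}]=w$. The gamma factor in $H$ has no zero near $(-1,0)$, and contributes the factor $1-r-w$ near $(1,0)$.
\end{proof}

\subsection{The branches $w_k$}\label{s-wk}
In a sufficiently small neighbourhood $U'\subset U$ of $[-1,1]$ the function $H(\cdot,0)$ has finitely many zeros. Let $Z$ be the set of these zeros other than $1$. Near $(U'\smallsetminus Z)\times\{0\}$ the quotient $H(r,w)/H(r,-w)$ is holomorphic and equal to $1$ for $w=0$; at $r=1$ this follows from Lemma~\ref{pm1}. We write the quotient as $e^{wg(r,w)}$, with $g$ holomorphic and even in $w$.

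Let $K\subset U'\smallsetminus Z$ be compact, and let $k\geq1$. If $r\in K$ and $|u|$ is large in terms of $K$ and $k$, then by Rouch\'e's theorem the equation
\begin{equation}\label{wk}
w\,\bigl(u+g(r,w)\bigr)=-2\pi ik
\end{equation}
has exactly one small solution $w_k(u)$. It is holomorphic in $u$, gives a point of $\Cv$, and satisfies
\begin{equation}\label{wkas}
u\,w_k(u)=-2\pi ik+O(1/|u|)\,.
\end{equation}
It is essential that $|u|$ can be large in two ways: because $r$ is small, or because $r$ has wound many times around $0$.

For small $r>0$ the number $\frac14(1-w_k^2)$ is an eigenvalue of $L_r$. Being analytic in $r$, it coincides with one of the countably many Rellich eigenvalues. From now on $\ld_k$ denotes \emph{that} eigenvalue. We have $\ld_k-\frac14\sim\pi^2k^2/\log^2r$ as $r\downarrow0$, so the $\ld_k$ are distinct. Proposition~\ref{all} will show that this agrees with the notation in the introduction.

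\subsection{Limits at weight zero}

\begin{lem}\label{limits}
Let $u$ run along a ray on which $\re u\to-\infty$. Let $\ld(u)$ be continuous, with $(u,\ld(u))\in\Cv$, and let it tend to $\ld_*\in\CC$.
\begin{enumerate}
\item[i)] If $\ld_*\in(-\infty,\frac14)$, then $\ld(u)=\ld_0(r)$ far out on the ray.
\item[ii)] If $\ld_*=\frac14$ and the ray is real, then $\ld(u)=\ld_k(r)$ far out on the ray, for some $k\geq1$.
\item[iii)] If $\ld_*\notin(-\infty,\frac14]\cup\Sigma$, then $\ld_*=\frac\rho2(1-\frac\rho2)$ for a non-trivial zero $\rho$ of $\zeta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ld_*$ correspond to $w_*$.

i) We take $w_*>0$. On a small circle around $w_*$ that misses $\ZZ$, the function $e^{wu}$ tends to $0$. So \eqref{W} shows that $c_0(-w)^{-1}e^{(w-1)u/2}W_0$ tends to $y^{(1-w)/2}$ on this circle, and by the maximum principle inside it. We may take for $e(0,\ld)$ the Eisenstein series multiplied by $1-w$. Then the equation of $\Cv$ converges to $w(w-1)\zeta^*(1+w)=0$. The only positive root is $w=1$, and it is simple. By Hurwitz's theorem $w_*=1$, and far out on the ray $\Cv$ has only one point near it. That point is $\ld_0(r)$, because for this eigenvalue $W_0$ is a multiple of $y^{r/2}e^{-\bt_0y/2}$.

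ii) For large $|u|$ the equation \eqref{curve} excludes $w=0$. It then says that $w(u+g)$ is a non-zero element of $2\pi i\ZZ$. This element is constant by continuity, and we can choose the sign of $w$ so that \eqref{wk} holds.

iii) Now $w_*$ is not real. If $H(0,w_*)H(0,-w_*)\neq0$, then $e^{wu}$ has a non-zero limit. By continuity $wu$ stays bounded, which is impossible. So the statement follows from \eqref{H0}.
\end{proof}

\section{Monodromy}\label{s-mon}

\subsection{The model equation}

\begin{lem}\label{model}
The meromorphic function $\Phi(\tau)=\sqrt\tau\cot\sqrt\tau$ defines a branched covering of $\CC$ with a discrete set of critical values. Its monodromy group contains all permutations of a regular fibre that move only finitely many points.
\end{lem}

\begin{proof}
On the circles $|\sqrt\tau|=(j+\frac14)\pi$ the function $|\cot\sqrt\tau|$ is bounded below, so $|\Phi|$ tends to infinity uniformly on them. Hence each component of the preimage of a disk is bounded, and maps properly onto the disk.

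We have $2\tau\Phi'=\Phi-\Phi^2-\tau$ and $\Phi'(0)\neq0$. So a critical point with critical value $c$ is equal to $c-c^2$, and satisfies $2\tau\Phi''=-1$. Thus the critical values form a discrete set, and over each of them lies exactly one critical point, which is simple. The monodromy group is therefore generated by transpositions. It is transitive, since the complement of a discrete set in the $\tau$-plane is connected. A transitive group generated by transpositions contains all transpositions.
\end{proof}

\subsection{Construction of the loops}

\begin{prop}\label{loops}
For each permutation $\sigma$ of $\{1,\ldots,N\}$ there is a closed path, based at a small $r>0$, along which $\ld_k$ continues to $\ld_{\sigma(k)}$ for $1\leq k\leq N$. We can keep $r$ in any given neighbourhood of $[-1,0]$, and the $N$ eigenvalues in any given neighbourhood of $\frac14$.
\end{prop}

\begin{proof}
We put $\xi=1+r$. By Lemma~\ref{pm1} we have $H=(\xi+w)H_1$, with $H_1$ holomorphic and without zeros on a closed bidisk $|\xi|,|w|\leq\kappa$, for some small $\kappa>0$. We fix a path in $U'\smallsetminus(Z\cup\{0\})$, close to the negative real axis, from a small negative number to $-1+\kappa$.

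Let $m$ be a large integer. We start at a point $r>0$ so small that $w_1,\ldots,w_N$ are defined on the circle through it. We wind $m+\frac12$ times around $0$, move out along the negative axis, and follow the fixed path. All along $|u|$ is large, so the $w_k$ continue as in \S\ref{s-wk}.

We arrive on the sheet $u=u_m+\log(-r)$, with $u_m=\log\frac\pi3+(2m+1)\pi i$. On the bidisk, \eqref{curve} takes the form
\[ w^{-1}\bigl(e^{w(u_m+g_1)}(\xi+w)-(\xi-w)\bigr)=0\,, \]
where $g_1=\log(-r)+w^{-1}\log\bigl(H_1(r,w)/H_1(r,-w)\bigr)$ is holomorphic, bounded, even in $w$ and independent of $m$. We substitute $w=2it/u_m$ and $\xi=-2c/u_m$. This gives
\begin{equation}\label{scaled}
c\,\frac{\sin t'}t=\cos t'\,,\qquad t'=t\,(1+g_1/u_m)\,.
\end{equation}
It is a holomorphic equation in $c$ and $\tau=t^2$. As $m\to\infty$ it converges on compact sets to the equation $c=\Phi(\tau)$.

We choose a regular value $c_0>0$ of $\Phi$ that is large in terms of $N$. For all large $m$ and $c_0\leq|c|\leq\frac12\kappa|u_m|$, Rouch\'e's theorem shows that \eqref{scaled} has exactly one root $t_k$ in each disk $|t+\pi k|<1$, $1\leq k\leq N$. The same holds for the limit equation at $c=c_0$; we call the squares of its roots $\tau_1,\ldots,\tau_N$. By \eqref{wkas}, the root $t_k$ corresponds to $w_k$ at the point $\xi=\kappa$ where we have arrived. We move $c$ through the annulus to $c_0$.

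By Lemma~\ref{model} there is a loop of regular values, based at $c_0$ and independent of $m$, that carries $\tau_k$ to $\tau_{\sigma(k)}$ for all $k\leq N$. Its $N$ lifts are compact and consist of simple roots. So for large $m$ the roots $t_k^2$ of \eqref{scaled} continue along this loop, stay near these lifts, and return as $t_{\sigma(k)}^2$. We go back to the starting point along the path by which we came.
\end{proof}

\section{All eigenvalues occur}\label{s-all}

By a \emph{family} we mean a pair $(\ld(r),\phi_r)$, real-analytic in $r\in(0,12)$ with values in $\RR\times C^\infty(\uhp)$, in which $\phi_r$ is a square integrable function of weight $r$ with $L_r\phi_r=\ld(r)\phi_r$, and is not zero for all $r$. The Rellich eigenvectors give families, by elliptic regularity. Conversely, the function $\ld$ of any family is one of the Rellich eigenvalues. We write $f_n\equiv0$ if the term of order $n$ vanishes for all $r$.

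\begin{lem}\label{dissolve}
If a family has $f_0\not\equiv0$, then $\ld=\ld_k$ for some $k\geq0$. If $k\geq1$, then $f_n\not\equiv0$ for all $n$.
\end{lem}

\begin{proof}
We first show that $\ld$ has a limit as $r\downarrow0$. With a normalized Rellich eigenvector $h$ we have $\ld'=(\partial_rq_r)(h,h)$. The value $q_r(h,h)$ is the sum of $q_r(h^{[0]},h^{[0]})$ and the integral \eqref{term} for $n=0$. The potential in that integral is $r^2(\frac{\pi^2y^2}{36}-\frac{\pi y}6)$. For $y\geq2$ it is non-negative and increases with $r$. Coercivity on $V_0$ gives $\ld'\geq-C(\ld+C)$ on $(0,1]$, for some constant $C\geq1$. So $(\ld+C)e^{Cr}$ is positive and non-decreasing, and the limit $\ld_*$ exists.

Suppose that $\ld_*>\frac14$. Expanding \eqref{weak} in the basis $\psi_j(r)$, we see that for real $(r,\ld)$ each element of $\E_0(r,\ld)$ with $f_0\neq0$ satisfies
\[ \frac{f_0(2)}{f_0'(2)}=\mathbf m(r,\ld):=\sum_{\delta_0\psi_j(r)\neq0}\frac{|\delta_0\psi_j(r)|^2}{\nu_j(r)-\ld}\;\in\;\mathbb P^1(\RR)\,. \]
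The sum of the terms with $\nu_j(0)\neq\ld_*$ is continuous near $(0,\ld_*)$. There are finitely many other terms. By analyticity, on a small interval $(0,r_1)$ each of their numerators is either identically zero or without zeros, and any two of their $\nu_j$ are either identical or nowhere equal. So on a rectangle $(0,r_1)\times(\ld_*-\e,\ld_*+\e)$ the map $\mathbf m$ is continuous, and takes the value $\infty$ only on finitely many disjoint graphs. Therefore its lift to the universal covering of $\mathbb P^1(\RR)$ is bounded.

Along the family we have $\mathbf m=W_0(2)/W_0'(2)$, first where $f_0\neq0$ and then everywhere by continuity. Here $w$ is purely imaginary with a non-zero limit, and
\[ W_0=2e^{u/2}\,\re\bigl(c_0(w)\,e^{wu/2}\mu_{0,w}\bigr)\,. \]
The factor $c_0(w)$ has a non-zero limit, and $\mu_{0,w}$ tends to a solution whose real and imaginary parts are independent. Since $|\im wu|\to\infty$, the ratio $W_0(2)/W_0'(2)$ winds around $\mathbb P^1(\RR)$ without bound. This is a contradiction.

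So $\ld_*\leq\frac14$, and Lemma~\ref{limits} gives $\ld=\ld_k$. If $k\geq1$, then $\phi_r$ is a multiple of $e(r,\ld_k(r))$ for small $r$, and no term of $e(0,\frac14)$ vanishes.
\end{proof}

\begin{prop}\label{all}
No family has $f_0\equiv0$. The Rellich eigenvalues of $L_r$ are the $\ld_k$ with $k\geq0$, each occurring once.
\end{prop}

\begin{proof}
We show by induction on $m\geq0$ that every family with $f_0\equiv0$ has $f_n\equiv0$ for $|n|\leq m$. This will imply the first statement. Assume the assertion for $m$, and let $(\ld,\phi)$ be a family with $f_0\equiv0$. By Lemma~\ref{reg} we have $\ld\geq9$ on $(0,1]$.

\rmrk{The order $-m-1$} The functions $\tilde\phi_r=\overline{\mathrm E\phi_{12-r}}$ form a family with eigenvalue $\ld(12-r)$, which is not $\ld_0$. Its term of order $n$ vanishes identically if and only if $f_{-1-n}\equiv0$. So $\tilde f_{-1}\equiv0$, and Lemma~\ref{dissolve} forces $\tilde f_0\equiv0$. The induction hypothesis gives $\tilde f_m\equiv0$, that is, $f_{-m-1}\equiv0$. This holds for every family with $f_0\equiv0$.

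\rmrk{The order $m+1$} The function $e^{-ir\theta}\phi_r$ is an eigenvector of $q_r$ on $V_0$, and is annihilated by $\delta_0$. For all but countably many $r$ it lies in the span of the finitely many $\psi_j(r)$ for which $\nu_j$ coincides with $\ld$ on $(0,12)$. If $\delta_0\psi_j\equiv0$ for all these $j$, we keep the $\psi_j$. Otherwise we pick $i$ among them with $\delta_0\psi_i\not\equiv0$, and take the combinations $(\delta_0\psi_i)\psi_j-(\delta_0\psi_j)\psi_i$. In both cases we obtain vectors that are analytic on $(-12,12)$, and span the kernel of $\delta_0$ in that span for almost all $r$.

These vectors satisfy \eqref{weak} with $b=0$. So each of them gives square integrable eigenfunctions $\chi_r$, $-12<r<12$, without term of order $0$. The functions $\overline{\chi_{-r}}$, $0<r<12$, are all zero or form a family. By the previous step their term of order $-m-1$ vanishes. Hence the term of order $m+1$ of $\chi_r$ vanishes for $r<0$, and by analyticity for all $r$. It follows that $f_{m+1}\equiv0$, which completes the induction.

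\medskip
By Lemma~\ref{dissolve} each Rellich eigenvalue is now one of the $\ld_k$. It occurs once, since $\E_0(r,\ld_k(r))$ has dimension $1$ for small $r$.
\end{proof}

Propositions \ref{loops} and~\ref{all} together give Theorem~\ref{A}. The graphs of the $\ld_k$ with $k\geq1$ therefore lie in one irreducible component $\Cv_1$ of $\Cv$. The branches of $\Lambda$ are the pieces of $\Cv_1$ that are graphs over the $u$-plane.

\subsection{Related work}
The question whether a cusp form survives a deformation was raised by Phillips and Sarnak \cite{PS85}; for the variation of the weight see \cite{Br85}. The use of a differential inequality to obtain a limit of an eigenvalue branch, followed by a study of the term of order $0$, is modelled on Wolpert \cite{Wo94} and on Hillairet and Judge \cite{HJ18}.

\section{Special values}\label{s-lim}

\begin{proof}[Proof of Theorem~\ref{B}, Part~i)]
We wind $m$ times around $0$ and continue $w_1$ to a small closed disk around $r=1$, as \S\ref{s-wk} allows. By \eqref{wkas}, $w_1$ tends to $0$ uniformly on this disk as $m\to\infty$. So for large $m$ the equation $w_1=1-r$ has a solution in the disk, by Rouch\'e's theorem. At this point the eigenvalue is $\ld_0(r)$. The space $\E_0$ is spanned by $e$, and contains $y^{r/2}\eta^{2r}$.
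\end{proof}

\begin{proof}[Proof of Part~ii)]
Rays and logarithmic spirals in the $r$-plane correspond to rays in the $u$-plane. No branch of $\Lambda$ equals $\ld_0$, so Lemma~\ref{limits} shows that each limit is in the list. The limit $\frac14$ is attained by $\ld_1$.

Let $\ld_*$ be one of the other numbers. It corresponds to a point $w_*$ with $\im w_*>0$. For one choice of the sign we have $H(0,\pm w_*)=0$. This follows from \eqref{H0} in Case~c), and from $e_0=0$ in Case~b). As $w_*$ is not real, we can choose a direction $e^{i\alpha}$ with $\cos\alpha<0$ and $\pm\re(w_*e^{i\alpha})>0$. Let $\Delta$ be a small closed disk around $w_*$ on which this inequality persists, and in which $H(0,w)H(0,-w)$ has no other zero.

Along a ray with direction $e^{i\alpha}$, the equation $H(r,\pm w)=e^{\mp wu}H(r,\mp w)$ of $\Cv$ converges on $\Delta$ to $H(0,\pm w)=0$. So far out on the ray it has roots in $\Delta$, and they tend to $w_*$. Outside a countable set of values of $u$, the curve $\Cv$ is a graph near each of its points. We take the ray so that it misses this set. Then a root continues analytically along it, and it remains to show that this root lies on $\Cv_1$.

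We start far out and move $u$ to the real axis, inside a half-plane $\re u<-L$ with $L$ large, avoiding the countable set. If the root stays in $\Delta$, it arrives as a germ of eigenvalues of $L_r$. By Proposition~\ref{all} this germ is some $\ld_k$, and $k\geq1$ since $\ld_0$ is near $0$. Otherwise the root reaches a point $(u_1,w_1)$ with $w_1\in\partial\Delta$.

In that case we join $w_1$ to a point of the positive imaginary axis, first along $\partial\Delta$ and then along a fixed arc in the upper half-plane. We take the arc so that it misses the zeros of $H(0,w)H(0,-w)$. Near this path, and for small $r$, we choose a branch $G(r,w)$ of $\log\bigl(H(r,w)/H(r,-w)\bigr)$. We can bound $G$ and $\partial_rG$ independently of $w_1$. For some integer $k$ the point $(u_1,w_1)$ satisfies
\[ u=-\bigl(2\pi ik+G(r,w)\bigr)/w\,. \]
Since $\re u_1<-L$ and $\im w_1>0$, the integer $k$ is positive and large. Since $r=3e^u/\pi$, the right hand side is a contraction of a fixed left half-plane in $u$, for each $w$ near the path. Its fixed point $u(w)$ is holomorphic, and continues our point on $\Cv$ to imaginary values of $w$. For such $w$ and real $r$ we have $|H(r,w)|=|H(r,-w)|$, because $e_0$ is a multiple of a real function. So $u(w)$ is real there. We have reached an arc of eigenvalues larger than $\frac14$, which lies on $\Cv_1$.
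\end{proof}

\section{Algebraic independence}\label{s-ind}

We use the monodromy twice. Around $r=0$ it makes the eigenvalues independent of each other and of $r$. Around $r=-12n$ it frees the term of order $n$.

\subsection{Independence of the eigenvalues}

\begin{lem}\label{dense}
Let $F(r,z_1,\ldots,z_N)$ be holomorphic on a connected neighbourhood of $[-1,0]\times\{0\}^N$. If $F(r,w_1^2,\ldots,w_N^2)=0$ for small $r>0$, then $F=0$.
\end{lem}

\begin{proof}
By Proposition~\ref{loops}, applied with more indices if necessary, we have $F(r,w_{k_1}^2,\ldots,w_{k_N}^2)=0$ for all distinct $k_1,\ldots,k_N\geq1$. We fix a small $r$ and let $\im u\to\infty$. By \eqref{wkas}, the lowest homogeneous part of $F(r,\cdot)$ vanishes at all points $(k_1^2,\ldots,k_N^2)$. These points are Zariski dense, so $F(r,\cdot)=0$.
\end{proof}

\subsection{The Fourier coefficients}
We fix $M\geq1$, and let $n$ run over $|n|\leq M$. For $w\notin\ZZ$ we define linear forms $A_n,B_n$ on $\E_M(r,\ld)$ by $f_n=A_n\mu_{n,w}+B_n\mu_{n,-w}$.

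The form $q_r-\ld$ on $V_M$ has a meromorphic inverse on $U_M\times\CC$. So for generic $(r,w)$ the space $\E_M$ has dimension $2M+1$, with a meromorphic basis. We claim that the $A_n$ are generically coordinates on it. Take $r=0$, and $w\in\frac12+\ZZ$ large and positive. Then
\[ \mu_{n,-w}=y^{(1-w)/2}\,{}_0F_1\bigl(1-\tfrac w2;\tfrac1{16}\bt_n^2y^2\bigr) \]
is positive and decreasing at $y=2$. If all $A_n$ vanish on an element, then \eqref{weak} gives $q_0(h,h)-\ld\|h\|^2\leq0$. As $\ld<0$, the element is zero. This proves the claim, and replacing $w$ by $-w$ proves it for the $B_n$. Thus $B=SA$ with a generically invertible matrix $S(r,w)$, meromorphic on $U_M\times\CC$. By \eqref{lagr}, $S$ is symmetric.

By \eqref{W}, the subspace $\E_0\subset\E_M$ is cut out by the equations
\begin{equation}\label{cut}
c_n(-w)\,A_n=X_n\,c_n(w)\,B_n\qquad(n\neq0)\,,
\end{equation}
with $X_n=(\e_n\bt_n)^w$. For generic $(r,w)$ near $(0,0)$ it is the line through $e$, and $A_n(e)B_n(e)\neq0$ for all $n$. For $n\neq0$ this holds because no term of $e(0,\frac14)$ vanishes, and for $n=0$ because $J(0,0)\neq0$.

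\begin{lem}\label{quad}
For generic $(r,w)$ near $(0,0)$, the quadratic forms $A_nB_n$ on $\E_M$ are algebraically independent.
\end{lem}

\begin{proof}
Write $\frac12A^{\mathsf T}SA=\sum_vs_vA^v$, where $v$ runs over the exponent vectors that occur. Then $A_nB_n=\sum_vv_ns_vA^v$. The Jacobian matrix with respect to the $\log A_n$ is $\sum_vs_vA^v\,vv^{\mathsf T}$. By the Cauchy--Binet formula, its determinant is a sum with one non-zero monomial for each basis of $\RR^{2M+1}$ consisting of vectors $v$. For a generic linear weight function there is a unique basis of maximal weight, whose monomial cannot cancel. So it suffices to show that the $v$ span $\RR^{2M+1}$.

If they do not, there is a real diagonal matrix $T\neq0$ with $TS=-ST$. Then $T^2$ commutes with $S$, and hence preserves the solutions of \eqref{cut}. These form a line through a vector without zero coordinates, so $T^2$ is scalar. Thus $T$ is invertible and $\det S=\det(-S)$. This is impossible, since $S$ is invertible and of odd size.
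\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
We put
\[ \rho_n(r,w)=\frac{A_n(e)\,B_n(e)}{c_n(w)\,c_n(-w)\,\e_n\bt_n}\,. \]
By \eqref{W}, this is the square of the coefficient of $W_n$ in $e$ if $n\neq0$. For $n=0$ the same is true at points of $\Cv$. The functions $\rho_n$ with $n\neq0$ are holomorphic near $[-1,0]\times\{0\}$ and even in $w$. Since $w^2A_0(e)B_0(e)=-J(r,w)J(r,-w)$, this also holds for $r\rho_0$, which is non-zero at $(0,0)$. We have $a_{k,n}^2=(\rho_n/\rho_0)(r,w_k)$.

Suppose that there is a polynomial relation involving the indices $k\leq N$ and $|n|\leq M$. By multiplying over all changes of sign, we obtain a non-zero polynomial $P$ in $r$, the $w_k^2$ and the $a_{k,n}^2$ that vanishes identically. After clearing the denominators $r\rho_0$ we can apply Lemma~\ref{dense}. It shows that
\begin{equation}\label{rel}
P\Bigl(r,\ \bigl(w_k^2\bigr)_k,\ \bigl((\rho_n/\rho_0)(r,w_k)\bigr)_{k,n}\Bigr)=0\,,
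\end{equation}
where now $r,w_1,\ldots,w_N$ are \emph{independent} variables.

Solving \eqref{cut} by Cramer's rule, we write $\rho_n/\rho_0$ as a rational function $R_n(r,w;X)$ of the vector $X$ of the $2M$ quantities $X_m$, $m\neq0$. Its coefficients are meromorphic on $U_M\times\CC$. After clearing denominators, \eqref{rel} is a polynomial relation between the functions $X_{m,k}=(\e_m\bt_m)^{w_k}$, with coefficients that are meromorphic on $U_M\times\CC^N$.

We continue $r$ around the points $-12m\in U_M$, $m\neq0$. One turn around $-12m$ multiplies $X_{m,k}$ by $e^{2\pi iw_k}$ for all $k$, and changes nothing else. If $1,w_1,\ldots,w_N$ are linearly independent over $\QQ$, then distinct monomials in the $X_{m,k}$ are multiplied by distinct characters of the group of these turns. So all coefficients in the relation vanish. This means that \eqref{rel} remains true with the $X_{m,k}$ as further independent variables.

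For generic $(r,w)$ near $(0,0)$, the solution of \eqref{cut} defines a rational map from the $2M$-dimensional space of all $X$ to the projective space of $\E_M$. It is dominant, because $X$ can be recovered from the ratios $A_n/B_n$. By Lemma~\ref{quad} the map $X\mapsto(R_n(r,w;X))_{n\neq0}$ is dominant as well. Hence $P=0$, a contradiction.

For the last statement, note that there are countably many polynomials over $\QQ$, and each non-zero one gives a function with isolated zeros in $(0,12)$.
\end{proof}

\subsection{The periods of $\eta^{2r}$}

\begin{proof}[Proof of Theorem~\ref{D}]
We write $\eta^{2r}(z)=\sum_{n\geq0}p_n(r)e^{ib_nz}$, with $b_n=\frac12\bt_n$. The $p_n$ are non-zero polynomials. Let $x=a/c$, with $\bigl(\begin{smallmatrix}a&*\\c&d\end{smallmatrix}\bigr)\in\Gamma$ and $c>0$. The transformation behaviour of $\eta^{2r}$ gives
\[ I(r,s;x)=\int_{1/c}^\infty\eta^{2r}(x+iy)\,y^{s-1}dy+\epsilon(r)\,c^{r-2s}\int_{1/c}^\infty\eta^{2r}\bigl(-\tfrac dc+iy\bigr)\,y^{r-s-1}dy\,, \]
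with $\epsilon(r)$ entire. The terms of order $n>M$ together contribute a function that is holomorphic for $\re r>-12(M+1)$. For the other terms we use that $\int_{1/c}^\infty e^{-by}y^{s-1}dy$ differs from $\Gamma(s)b^{-s}$ by a function that is entire in $b$ and meromorphic in $s$, with poles only at integers.

Put $\ell_n=\log b_n$ and $Y_n=e^{-r\ell_n}$. At $s=r-1-j$ we have $b_n^{-s}=Y_nb_n^{j+1}$ and $b_n^{s-r}=b_n^{-j-1}$. So $(\partial_s^lI)(r,r-1-j;x)$ is the sum of a polynomial in $\ell_0,\ldots,\ell_M$, with coefficients meromorphic on $\re r>-12(M+1)$, and of
\begin{equation}\label{Yterm}
\sum_{n=0}^MY_n\;p_n(r)\,e^{ib_nx}\,b_n^{j+1}\sum_{m=0}^l\binom lm\,\Gamma^{(l-m)}(r-1-j)\,(-\ell_n)^m\,.
\end{equation}

Suppose that a polynomial $P(r;\cdot)\neq0$ with meromorphic coefficients vanishes on finitely many of these functions. We may assume that their triples $(x,j,l)$ form a set that is closed under lowering $l$. We fix an irrational $r>0$ at which the coefficients are finite, $P(r;\cdot)\neq0$, and no $p_n$ vanishes.

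The sequences $n\mapsto e^{2\pi inx}b_n^j\log^lb_n$ are linearly independent, as one sees by restricting to residue classes and comparing growth. The coefficients of $Y_n$ in \eqref{Yterm}, divided by $p_n(r)b_n$, arise from them by an invertible triangular transformation. So for large $M$ the vectors of coefficients of $Y_0,\ldots,Y_M$ span the space on which $P(r;\cdot)$ is defined.

Winding $m_n$ times around the point $-12n$ replaces $(\ell_n,Y_n)$ by $(\ell_n+2\pi im_n,\,Y_ne^{-2\pi irm_n})$. Since $r$ is irrational, these values are Zariski dense in $(\CC\times\CC^*)^{M+1}$. So the relation holds for all values of the $\ell_n$ and $Y_n$. If we keep the $\ell_n$ at their original values and let the $Y_n$ vary, we get $P(r;\cdot)=0$, a contradiction. The last statement follows as in Theorem~\ref{C}.
\end{proof}

\subsection{Related work}
That a first derivative of an $L$-function is a derivative of periods with respect to the weight is observed in \cite[\S9.4]{BCD}, on the basis of a formula of Goldfeld. The period function of $\eta^{2r}$ and the associated quantum modular form are described in \cite[\S2.4, \S14.1]{BCD}. The periods in Theorem~\ref{D} are the data that enter both.

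\end{document}
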